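\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\theoremstyle{plain}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\vol}{\operatorname{vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Orb}{\operatorname{Orb}}
\newcommand{\Diff}{\operatorname{Diff}}
\def\cC{{\mathcal C}}
\def\cD{{\mathcal D}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\cS{{\mathcal S}}
\def\cU{{\mathcal U}}
\def\cV{{\mathcal V}}
\def\cZ{{\mathcal Z}}
\def\vep{\varepsilon}
\def\EE{{\mathbb E}}
\def\PP{{\mathbb P}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}

\title[Skeletons away from homoclinic tangencies]{Skeletons and physical measures away from homoclinic tangencies}
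\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every diffeomorphism of a closed manifold can be $C^1$ approximated by one with a homoclinic tangency, by one with infinitely many sinks, or by one with a \emph{robust skeleton}. The latter is a finite set of periodic points that determines the number, supports and basins of the physical measures of all $C^1$-nearby $C^{1+\alpha}$ diffeomorphisms. These basins cover almost every point, are open up to zero volume, and vary continuously. Thus, on an open and dense set, the skeleton theorem of Dolgopyat, Viana and Yang needs no hypothesis on Lyapunov exponents. The main tool is a small-scale random perturbation that controls all Gibbs $u$-states at once.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1} \tableofcontents

\section{Introduction}

A partially hyperbolic diffeomorphism has \emph{mostly contracting center}, in the sense of Bonatti, Viana~\cite{BV}, when all its Gibbs $u$-states have negative center Lyapunov exponents. Dolgopyat, Viana, Yang~\cite{DVY} proved that the physical measures of such a map correspond bijectively to the points of a finite set of saddles, the skeleton. Unstable manifolds of these saddles give the supports, and stable manifolds give the closures of the basins.

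Skeletons were later obtained for mostly expanding center by Yang~\cite{Y2}, and for a mixture of the two behaviors by Mi, Cao~\cite{MC}. Hua, Yang, Yang~\cite{HYY} studied $C^1$ perturbations of mostly contracting maps. For centers with several dominated subbundles, Burguet~\cite{Bu} and Cao, Mi~\cite{CM} proved that finitely many basins cover almost every point. In all these works the relevant measures are \emph{assumed} to be hyperbolic.

Palis~\cite{Pa} conjectured that a dense set of systems has finitely many physical measures whose basins cover almost every point. Without assumptions on the exponents, this was proved by Tsujii~\cite{Ts} for partially hyperbolic surface endomorphisms, and by Viana, Yang~\cite{VY} for certain accessible maps with circle center leaves. Away from homoclinic tangencies, Cao, Mi, Yang~\cite{CMY} obtained density of the \emph{existence} of an SRB measure. On the topological side, for one-dimensional center, Crovisier, Potrie, Sambarino~\cite{CPS} proved $C^1$ open and dense finiteness of quasi-attractors; see also Crovisier, Potrie~\cite{CP}, where related work on Gibbs $u$-states in dimension three is announced.

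Here we obtain the whole skeleton picture, in any dimension, with no assumption on the exponents and without assuming partial hyperbolicity.

\subsection{Robust skeletons}

Let $M$ be a closed connected manifold of dimension $d$. We write $C^{1+}$ for $C^{1+\alpha}$ with some $\alpha>0$. The \emph{basin} $B(\mu)$ of an invariant probability is the set of points whose empirical measures converge to $\mu$, and $\mu$ is \emph{physical} if $\vol B(\mu)>0$. The \emph{essential basin} is the set of Lebesgue density points of $B(\mu)$. A \emph{trapping region} for $f$ is an open set $U$ with $f(\overline U)\subset U$.

Let $p_1,\dots,p_k$ be hyperbolic periodic points of $f\in\Diff^1(M)$, possibly of different indices. We call $\{p_1,\dots,p_k\}$ a \emph{robust skeleton} if there are pairwise disjoint trapping regions $U_i\ni p_i$ and a $C^1$ neighborhood of $f$ in which every $C^{1+}$ diffeomorphism $g$ has the following properties. We keep the name $p_i$ for the continuations.
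\begin{enumerate}
\item There are exactly $k$ physical measures $\mu_1(g),\dots,\mu_k(g)$, and their basins cover Lebesgue almost every point. Each is an ergodic hyperbolic SRB measure or is carried by a sink.
\item The support of $\mu_i(g)$ equals the closure of $W^u(\Orb(p_i))$, and also the homoclinic class of $\Orb(p_i)$.
\item Up to zero volume, $B(\mu_i(g))$ is the open set $A_i(g)=\bigcup_{n\ge0}g^{-n}(U_i)$. The essential basin, the set $A_i(g)$ and $W^s(\Orb(p_i))$ have the same closure.
\end{enumerate}

\begin{main}\label{t.A}
There is an open set $\cO\subset\Diff^1(M)$, all of whose elements have a robust skeleton, such that every diffeomorphism can be $C^1$ approximated by diffeomorphisms that have a homoclinic tangency, or have infinitely many sinks, or belong to $\cO$.
\end{main}

A diffeomorphism with a uniformly expanding bundle has no sinks, so for partially hyperbolic maps the second alternative is absent. In some classes the first one can be dropped too. Let $\cP_l$ be the open set of $C^1$ diffeomorphisms with a dominated splitting
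$$
TM=E^s\oplus L_l\oplus\dots\oplus L_1\oplus E^u,
$$
where $E^s$ is uniformly contracting, $E^u\neq0$ is uniformly expanding and $\dim L_j=1$.

\begin{main}\label{t.B}
The set $\cO$ is dense in every $\cP_l$, and also in a $C^1$ neighborhood of every $C^{1+}$ diffeomorphism with mostly contracting center. Moreover, $\cP_1$ has an open and dense subset in which every transitive $C^{1+}$ diffeomorphism has a unique physical measure and has either mostly contracting or mostly expanding center.
\end{main}

Mostly expanding means that all Gibbs $u$-states have positive center exponents. Some exceptional set is unavoidable: the product of an Anosov map with the identity of the circle has no physical measure.

Property (3) is stronger than the description of basins in~\cite{DVY}, and it excludes intermingled basins such as those of Kan~\cite{Kan}. The question whether these can be robust on a closed manifold was raised in~\cite{DVY}, and answered negatively for a class of maps of the $3$-torus by Ures, V\'asquez~\cite{UV}. Our results give a negative answer, in the $C^1$ topology, wherever $\cO$ is dense.

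\subsection{Dependence on the diffeomorphism}

The next statement requires no common bound on the H\"older norms of the derivatives.

\begin{main}\label{t.C}
Let $g_n$ and $g\in\cO$ be $C^{1+}$ diffeomorphisms with $g_n\to g$ in the $C^1$ topology. Then, for every $i$, we have $\mu_i(g_n)\to\mu_i(g)$ in the weak$^*$ topology and $\vol\big(B(\mu_i(g_n))\,\Delta\,B(\mu_i(g))\big)\to0$.
\end{main}

These results fall short of the Palis conjecture in three ways. Density is obtained only in the $C^1$ topology. Nothing is claimed near homoclinic tangencies, beyond Theorem~\ref{t.B}. Finally, we do not prove that there are finitely many sinks on an open and dense set away from tangencies. That assertion is part of \cite[Theorem~4.1]{Cr}, where it rests on announced work of Crovisier, Pujals, Sambarino. We do not use it; granting it, the second alternative in Theorem~\ref{t.A} disappears.

The core of the proof is Proposition~\ref{p.pert}. We compose $f$ with a small-scale random diffeomorphism, chosen once and for all. Typical points of an unstable leaf keep meeting new random parameters, so they behave as under independent noise. A concentration inequality makes this true on all leaves simultaneously. The noise is designed to raise a center exponent, by the mechanism of Shub, Wilkinson~\cite{SW} and Baraviera, Bonatti~\cite{BB}. Zero exponents of Gibbs $u$-states had been removed near special maps by Dolgopyat~\cite{Do} and Ara\'ujo, V\'asquez~\cite{ArV}. The use of zero-noise limits to find SRB measures follows Cowieson, Young~\cite{CY} and~\cite{CMY}, and perturbations with many independent local parameters appear in~\cite{Ts}.

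\section{Gibbs states and hyperbolic blocks}

\subsection{Filtrations}

A \emph{filtration} for $f$ is a sequence of trapping regions $\emptyset=V_0\subset\dots\subset V_m=M$. It is also a filtration for every $g$ uniformly close to $f$. Its \emph{pieces} are the maximal $g$-invariant subsets $\Lambda(g)$ of the sets $V_a\setminus V_{a-1}$. They are compact and vary upper semi-continuously with $g$ in the $C^0$ topology. Each chain recurrence class lies in a piece and, by Conley's theory, one can refine the filtration so that this piece is arbitrarily close to the class. Since fine pseudo-orbits cannot leave a trapping region,
\begin{equation}\label{e.convex}
\parbox{0.85\textwidth}{for every neighborhood $W$ of $\Lambda(f)$ there is a neighborhood $W'$ such that all sufficiently fine pseudo-orbits with both ends in $W'$ are contained in $W$.}
\end{equation}
The chain recurrence class of $p$ is denoted $C(p,g)$. It varies upper semi-continuously with $(p,g)$ in the $C^0$ topology.

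In a dominated splitting $E\oplus F$, the bundle $F$ is the dominating one. A dominated splitting over $\Lambda(f)$ has a continuation over $\Lambda(g)$ for $g$ $C^1$ close to $f$, which we denote by the same letters.

\subsection{Gibbs states}

Let $g$ be $C^{1+}$ and $E\oplus F$ be dominated over $\Lambda(g)$. A \emph{Gibbs $F$-state} is an invariant probability on $\Lambda(g)$ with positive exponents along $F$, whose conditional measures on the Pesin manifolds $W^F(x)$ tangent to $F$ are absolutely continuous. Its ergodic components are Gibbs $F$-states. If $\nu$ is an ergodic Gibbs $F$-state then, for $\nu$-almost every $x$, the leaf $W^F(x)$ lies in $\supp\nu$ and Lebesgue almost every point of it is in $B(\nu)$. See~\cite{LY,Va} and \cite[Chapter~11]{BDV}. When the exponents along $E$ are negative, $\nu$ is a hyperbolic SRB measure.

Now let $g$ be $C^1$ and suppose that $\Lambda(g)$ has a dominated splitting whose dominating bundle $E^u\ne0$ is uniformly expanding. Let $h^u(g,\nu)$ be the entropy along the strong unstable lamination, and let $G(g)$ be the set of invariant probabilities on $\Lambda(g)$ such that
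$$
h^u(g,\nu)=\int\log|\det Dg\mid E^u|\,d\nu.
$$
This set may be empty. We call a set of invariant probabilities \emph{hereditary} if it is compact and contains almost every ergodic component of each of its elements.

\begin{lemma}\label{l.G}
The set $G(g)$ is convex and hereditary. If $g$ is $C^{1+}$, it is the set of Gibbs $u$-states (Gibbs $E^u$-states) on $\Lambda(g)$. If $g_n\to g$ in the $C^1$ topology, every accumulation point of measures $\nu_n\in G(g_n)$ is in $G(g)$.
\end{lemma}

\begin{proof}
The function $h^u$ is the integral of its values on ergodic components, and it never exceeds $\int\log|\det Dg\mid E^u|\,d\nu$. For $C^{1+}$ maps, equality characterizes Gibbs $u$-states. See~\cite{LY,Br} and \cite[Section~2]{CYZ}. It remains to see that $h^u$ is upper semi-continuous in $(g,\nu)$. This is due to Yang~\cite{Y1} when $E^u$ is defined on all of $M$. We recall the argument, in a form close to~\cite{HHW}, to show that it is local.

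Let $(g_n,\nu_n)\to(g,\nu)$. Using balls of generic radii, take a finite partition $\alpha$ of small diameter such that, for each of these countably many measures, the $\delta$-neighborhood of $\partial\alpha$ has measure $O(\delta)$. Let $\alpha^u$ be the partition of the piece obtained by cutting the atoms of $\alpha$ into local unstable plaques. Put $\alpha_m=\bigvee_{i=1}^mg^{-i}\alpha$ and $a_m=H_\nu(\alpha_m\mid\alpha^u)$. Since $\alpha_m\vee\alpha^u=\bigvee_{i=0}^mg^{-i}\alpha^u$, the differences $a_{m+1}-a_m$ decrease to $H_\nu(g^{-1}\xi\mid\xi)$, where $\xi=\bigvee_{i\ge0}g^i\alpha^u$. By Borel--Cantelli, the increasing partition $\xi$ is subordinate to the unstable lamination. Hence $h^u(g,\nu)=\inf_m a_m/m$, and likewise for $(g_n,\nu_n)$.

Label each plaque by its atom of $\alpha$ and its intersection with a fixed transversal. The joint distribution of this label and of the atom of $\alpha_m$ converges as $n\to\infty$. The conditional entropy of a finite-valued variable is upper semi-continuous under convergence in distribution. So each $a_m$ is upper semi-continuous along the sequence, and so is $h^u$.
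\end{proof}

\subsection{Blocks}

Let $E\oplus F$ be a dominated splitting over a piece $\Lambda(f)$. Continuous functions $\psi^u,\psi^s:M\to\RR$ are \emph{gauges} if, for some $N\geq1$,
$$
\psi^u>\frac1N\log\|Df^{-N}\mid F\|\quad\text{and}\quad
\psi^s>\frac1N\log\|Df^{N}\mid E\|\quad\text{on }\Lambda(f).
$$
Given $K>0$, let $H^u(g)$ be the set of $x\in\Lambda(g)$ such that
$$
\sup_{m\ge0}\sum_{t<m}\psi^u(g^{-t}x)<K\quad\text{and}\quad
\limsup_{m\to\infty}\frac1m\sum_{t<m}\psi^u(g^{-t}x)<0,
$$
where sums start at $t=0$. Define $H^s(g)$ in the same way, with $\psi^s$ and forward iterates. Averaging over residues modulo $N$, we find $C,\kappa>0$ such that
\begin{equation}\label{e.gauge}
\log\|Dg^{-m}\mid F(x)\|\le C-\kappa m+\sum_{t<m}\psi^u(g^{-t}x)
\end{equation}
on $\Lambda(g)$ for all $g$ in a $C^1$ neighborhood of $f$, and similarly for $E$. So, by domination, points of $H^u(g)$ have local unstable manifolds of uniform size tangent to $F$, and points of $H^s(g)$ have local stable manifolds of uniform size tangent to $E$ (see \cite[Section~8]{ABC}).

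Let $B$ be an open ball so small that every such unstable manifold of a point in $B$ cuts transversely every such stable manifold of a point in $B$. We call
$$
P(g)=H^u(g)\cap H^s(g)\cap B
$$
a \emph{block}. An ergodic measure that charges $P(g)$ gives negative integrals to both gauges, so it is hyperbolic with stable bundle $E$ and unstable bundle $F$. If $p\in P(g)$ is periodic, that measure is supported in $C(p,g)$.

We need the mass of a block to be lower semi-continuous, even under $C^0$ limits. Related uniform estimates appear in~\cite{AnV,MC}.

\begin{lemma}\label{l.tail}
Let $\nu$ be invariant under a homeomorphism $g$, and let $\psi$ be continuous with negative time averages $\nu$-almost everywhere. Let $(X^n_t)_{t\in\ZZ}$ be stationary processes in $M$ such that the law of $X^n_0$ tends to $\nu$ and $d(g(X_0^n),X_1^n)\to0$ in probability. For every $\delta>0$ there are $\eta,K_0>0$ such that, for large $n$, with probability at least $1-\delta$,
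$$
\sum_{t<m}\psi(X^n_t)\le K_0-\eta m\quad\text{for all }m\ge0.
$$
The same holds with $X^n_{-t}$ in place of $X^n_t$.
\end{lemma}

\begin{proof}
Let $\psi^*<0$ be the time average. Take $\eta$ with $\nu(\psi^*>-2\eta)<\delta/4$, so that $\int(\psi^*+2\eta)^+d\nu\le\delta\eta/2$. Put
$$
Y_t=\Big(2\eta+\frac1{m_0}\sum_{i<m_0}\psi(X^n_{t+i})\Big)^+.
$$
By the ergodic theorem we can fix $m_0$ such that $\EE Y_0<\delta\eta$ for all large $n$. By the maximal inequality, with probability at least $1-\delta$ we have $\sum_{t<m}Y_t\le\eta m$ for all $m$. This gives the claim with $K_0=2m_0\|\psi\|_\infty$. The backward case is identical.
\end{proof}

\begin{corollary}\label{c.lsc}
Let $g_n\to g$ uniformly, and let $\nu_n\to\nu$ with $\nu_n$ invariant on $\Lambda(g_n)$. If $\psi^u$ has negative time averages $\nu$-almost everywhere then
$$
\liminf_n\nu_n(H^u(g_n)\cap B)\ge\nu(H^u(g)\cap B).
$$
If $\psi^s$ also has this property then $\liminf_n\nu_n(P(g_n))\ge\nu(P(g))$.
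\end{corollary}

\begin{proof}
Outside a set of $\nu_n$-measure $\delta$, Lemma~\ref{l.tail} gives all the conditions defining $H^u(g_n)$, except for the finitely many with $m\le K_0/\eta$. These are open conditions on the point and the map. The same applies to $H^s$.
\end{proof}

We say that $\nu$ \emph{expands} $F$ if some gauge $\psi^u$ has negative time averages $\nu$-almost everywhere.

\begin{lemma}\label{l.block}
Let $\cZ$ be a hereditary set of measures on $\Lambda(f)$ with positive exponents along $F$. Then every element of $\cZ$ expands $F$.

Suppose also that $\nu\in\cZ$ has negative exponents along $E$ on a set of positive measure, and that every ergodic measure of $f$ is a limit of periodic measures. Then there is a block such that $\psi^u$ has negative integral for every element of $\cZ$, $\nu(P(f))>0$, and $P(f)$ contains a periodic point in the chain recurrence class of an ergodic component of $\nu$.
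\end{lemma}

\begin{proof}
Each element of $\cZ$ gives negative integral to $\log\|Df^{-N}\mid F\|$ for some $N$. This is an open condition and passes to multiples of $N$, so one $N$ serves for all of $\cZ$. Take $\psi^u$ slightly above $\frac1N\log\|Df^{-N}\mid F\|$. Heredity gives the first claim.

Passing to a multiple of $N$, we also get a gauge $\psi^s$ with negative averages on a set of positive $\nu$-measure. Choose $K$ and then $B$ so that $\nu(P(f))>0$. Some ergodic component charges $P(f)$. Periodic measures close to it lie in $\Lambda(f)$ and charge $P(f)$, by Corollary~\ref{c.lsc}.
\end{proof}

The last lemma of this section is the usual Hopf argument; compare~\cite{HHTU}.

\begin{lemma}\label{l.hopf}
Let $g$ be $C^{1+}$, let $p\in P(g)$ be periodic, and let $\nu_0$ be an ergodic Gibbs $F$-state that charges $P(g)$. Then $\supp\nu_0$ equals the closure of $W^u(\Orb(p))$ and the homoclinic class of $\Orb(p)$.

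Let $\nu$ be an ergodic Gibbs $\tilde F$-state, with $\tilde F\supset F$, such that $W^{\tilde F}(x)$ cuts $W^s(\Orb(p))$ transversely for a set of $x$ of positive measure. Then $\nu=\nu_0$. In particular, $\nu_0$ is the only ergodic Gibbs $F$-state that charges $H^u(g)\cap B$.
\end{lemma}

\begin{proof}
The support contains a leaf that cuts $W^s(p)$ transversely, so it contains $W^u(\Orb(p))$. A typical point of $P(g)$ returns to $P(g)$ infinitely often in both time directions. Thus its local stable and unstable manifolds are $C^1$ accumulated by those of $\Orb(p)$, and it lies in the homoclinic class. This proves the first claim.

The local stable manifolds of the points of $P(g)\cap B(\nu_0)$ form an absolutely continuous lamination, contained in $B(\nu_0)$. It meets a typical local unstable manifold, and therefore $W^u_{loc}(p)$, in a set of positive Lebesgue measure. By the inclination lemma, some iterate of $W^{\tilde F}(x)$ contains an open set smoothly foliated by disks $C^1$ close to $W^u_{loc}(p)$. So $B(\nu_0)$ has positive measure in $W^{\tilde F}(x)$, where almost every point belongs to $B(\nu)$.
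\end{proof}

\section{Regularizing perturbations}

Throughout this section $\Lambda$ is a piece with a uniformly expanding dominating bundle $E^u\ne0$. Let $f_0$ and $g_n$ be $C^\infty$ diffeomorphisms, in a $C^1$ open set where this structure persists. The sequence $(g_n)$ \emph{regularizes} $f_0$ if $g_n\to f_0$ uniformly and every accumulation point $\mu$ of measures $\nu_n\in G(g_n)$ has the following property:
\begin{quote}
$\mu$ is a Gibbs $F$-state of $f_0$, for every dominated splitting $E\oplus F$ over $\Lambda(f_0)$ such that $\mu$ expands $F$.
\end{quote}
Taking $F=E^u$, we see that $\mu\in G(f_0)$. For a line bundle $L$ in a dominated splitting, write $\lambda_L(g,\nu)=\int\log\|Dg\mid L\|\,d\nu$.

\begin{proposition}\label{p.pert}
\begin{itemize}
\item[(a)] Every $C^\infty$ diffeomorphism $f_0$ as above is the $C^1$ limit of a regularizing sequence.
\item[(b)] Let $f$ be $C^1$, with a dominated splitting $E\oplus L\oplus F'$ over $\Lambda(f)$ such that $\dim L=1$ and $F'\ne0$. For every $C^1$ neighborhood $\cV$ of $f$ there are $c>0$ and a $C^1$ neighborhood $\cV_0\subset\cV$ of $f$ with the following property. Given a $C^\infty$ map $f_0\in\cV_0$ and a trapping region $U$ of $f_0$, possibly empty, there is a sequence $g_n\in\cV$ that regularizes $f_0$ and satisfies
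$$
\liminf\lambda_L(g_n,\nu_n)\ge\lambda_L(f_0,\mu)+c
$$
along any subsequence such that $\nu_n\in G(g_n)$, $\nu_n(U)=0$ and $\nu_n\to\mu$. On $\overline U$, the $g_n$ coincide with diffeomorphisms that converge to $f_0$ in the $C^1$ topology.
\end{itemize}
\end{proposition}

We prove both parts together. For (a), take $f=f_0$ and $\vep=0$ below, and ignore everything that concerns $L$.

\subsection{The construction}\label{ss.constr}

Fix an adapted metric. Choose a narrow cone field $\cC$ around $E^u$, a compact neighborhood $W$ of $\Lambda(f)$, a $C^1$ neighborhood $\cU$ of $f$, and $\sigma>1$, $\delta_0>0$, such that for all $g\in\cU$ we have $\Lambda(g)\subset\operatorname{int}W$ and, on the $10\delta_0$-neighborhood of $W$:
\begin{itemize}
\item $Dg$ preserves $\cC$, expands its vectors by at least $\sigma$, and the graph transform contracts;
\item the logarithm of the Jacobian of $Dg$ on planes in $\cC$ varies by less than $10^{-3}\log\sigma$ over any ball of radius $4\delta_0$;
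\item disks of radius $\delta_0$ tangent to $\cC$ are graphs, on which the intrinsic distance is at most $\sigma^{1/2}$ times the ambient one.
\end{itemize}
Planes and disks in a cone field have the dimension of the corresponding bundle.

In case (b), put $F=L\oplus F'$, extend the bundles continuously to $W$, and require also that narrow cone fields around $F$ and $F'$ be invariant. For a plane $\Pi$ close to $F$, let $\pi_\Pi$ be the projection onto $\Pi$ along $E$. For $\Pi'$ close to $F'$, let $\pi_{\Pi'}$ be the projection onto $\Pi'$ along $E\oplus L$.

Take small charts, indexed by $a=1,\dots,A$, with smooth functions $0\le\chi_a\le1$ supported in them such that the interiors of the sets $\{\chi_a=1\}$ cover $M$. If chart $a$ meets $W$, pick unit vectors $e\in F'$ and $e'\in L$ at one of its points. In the coordinates of the chart, let $v_a=e-e'$ and let $\ell_a$ be a linear form with $\ell_a(e)=\ell_a(e')=1$, of uniformly bounded norm. For the other charts set $v_a=0$, $\ell_a=0$. At the chosen point, $\ell_a(\pi_Fv_a)=0$ and $\ell_a(\pi_{F'}v_a)=1$. So, if the cones are narrow and the charts small,
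\begin{equation}\label{e.proj}
|\ell_a(\pi_\Pi v_a)|\le\tfrac14\quad\text{and}\quad\tfrac34\le|\ell_a(\pi_{\Pi'}v_a)|\le2
\end{equation}
at the points of $W$ in the chart, for all planes in slight enlargements of the cones.

Next fix a small $\vep>0$, put $c=2^{-d-5}\vep^2$, and choose $\cV_0$ small. For $f_0\in\cV_0$, the bundles of $f_0$ extend to $W$ close to those of $f$, and \eqref{e.proj} still holds. From now on we use these extensions. Let $\Lambda^*$ be the maximal $f_0$-invariant subset of $\Lambda(f_0)\setminus U$. It is disjoint from $\overline U$. Take a small compact neighborhood $W^*$ of $\Lambda^*$, with $f_0(W^*)\subset\operatorname{int}W$. Take a smooth $\zeta:M\to[0,1]$, equal to $1$ near $W^*$ and supported in $\operatorname{int}W\setminus\overline U$.

Let $w\ge0$ be smooth, supported in $(-1,1)^d$, with $\sum_{i\in\ZZ^d}w(\cdot-i)=1$. Let $r>0$ be small. To each pair $(a,i)$ attach a \emph{label} $(\xi_{a,i},\theta_{a,i})$, where $\xi_{a,i}$ is uniform in the unit ball of $\RR^d$ and $\theta_{a,i}$ is uniform in $\RR/2\pi\ZZ$. All these variables are independent, and $\omega$ denotes their collection. In chart $a$ define
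\begin{equation}\label{e.h}
h_a(y)=y+r^3\chi_a(y)\sum_iw\Big(\frac yr-i\Big)\Big[\xi_{a,i}+\vep\,\zeta(y)\sin\Big(\frac{\ell_a(y)}{r^3}+\theta_{a,i}\Big)v_a\Big],
\end{equation}
and let
$$
g_\omega=f_0\circ h_A\circ\dots\circ h_1.
$$
Constants $C$ below may depend on $f_0$ and $\zeta$, but not on $r$ or $\omega$. We have
\begin{equation}\label{e.Dh}
\begin{gathered}
Dh_a(y)=I+\rho_a\,v_a\otimes\ell_a+O(r^2),\quad\text{where}\\
\rho_a=\vep\chi_a(y)\zeta(y)\sum_iw\Big(\frac yr-i\Big)\cos\Big(\frac{\ell_a(y)}{r^3}+\theta_{a,i}\Big).
\end{gathered}
\end{equation}
So, if $\vep$ and $\cV_0$ were chosen small, $g_\omega\in\cU\cap\cV$ for all small $r$. Moreover, $g_\omega$ is at $C^0$ distance $O(r^3)$ from $f_0$ and has $C^2$ norm $O(r^{-3})$. When $\vep=0$ it tends to $f_0$ in the $C^1$ topology, and its restriction to $\overline U$ does not depend on $\vep$. This accounts for the claims of $C^1$ convergence in the proposition. It remains to choose $\omega$ well.

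\subsection{Independent noise}

We first draw new labels at each step. Consider the Markov chain $X_{t+1}=g_{\omega_t}(X_t)$, with independent $\omega_t$. Let $T=\lceil(\log r)^2\rceil$. Let $\cN_r$ be the compact convex set of measures $\frac1T\sum_{t<T}\operatorname{law}(X_t)$, where the law of $X_0$ is arbitrary.

\begin{lemma}\label{l.noise}
Let $\mu$ be a limit of measures $\mu_r\in\cN_r$ along a sequence $r\to0$. Then $\mu$ is $f_0$-invariant. If it is supported in $\Lambda(f_0)$ and expands the dominating bundle $F$ of some dominated splitting over $\Lambda(f_0)$, then it is a Gibbs $F$-state.
\end{lemma}

\begin{proof}
Invariance is clear. Define $\hat h_a$ by erasing the term $\ell_a(y)/r^3$ in \eqref{e.h}. Since the phases are uniform, $\hat h_a(y)$ and $h_a(y)$ have the same law for each $y$. So we may generate the chain by the maps $\hat g_\omega=f_0\circ\hat h_A\circ\dots\circ\hat h_1$. These are $O(r)$-close to $f_0$ in the $C^2$ topology.

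Let $\psi^u$ be a gauge with negative averages $\mu$-almost everywhere. Choose a narrow cone field around $F$, on a neighborhood of $\Lambda(f_0)$, which is invariant under all the $\hat g_\omega$ and such that the analogue of \eqref{e.gauge} holds for their compositions on planes in the cone. Let $W'$ be given by \eqref{e.convex} for a smaller neighborhood, and let $\tau$ be the first time that $X_t\in W'$.

Fix $\delta>0$. Extending $(X_t)_{t<T}$ periodically and shifting it at random gives a stationary process to which Lemma~\ref{l.tail} applies. Since also $\mu(W')=1$, for small $r$ a uniformly chosen $t<T$ is \emph{good} with probability at least $1-2\delta$, in the sense that
$$
X_t\in W',\qquad t\ge\tau+T^{2/3},\qquad\sum_{i<m}\psi^u(X_{t-i})\le K_0\ \text{ for all }m\le t.
$$

Given the path up to time $\tau$, choose $a$ and $i$ such that $\chi_a=1$ near $X_\tau$ and $w(X_\tau/r-i)\ge2^{-d}$. Condition on all the remaining randomness, except the variable $\xi_{a,i}$ of step $\tau$. Then $\hat h_a\circ\dots\circ\hat h_1(X_\tau)$ is uniform in a coordinate ball of radius comparable to $r^3$. Slice this ball into parallel flat disks in the direction of $F$, and condition on the slice. Outside an event of probability $O(r)$, the point is at distance at least $r^4$ from the boundary of its slice.

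At a good time $t$ we are in the situation of the hyperbolic times of Alves, Bonatti, Viana \cite[Section~2]{ABV}; see~\cite{AAV} for compositions of $C^2$-nearby maps. Namely, $X_t$ is the center of a disk $\Delta$ of radius $\delta_1(K_0)$ in the image of the slice, whose preimages shrink exponentially. It does fit in that image, because $e^{-\kappa T^{2/3}/2}\ll r^4$. The tangent planes of these disks are uniformly H\"older, and the conditional density of $X_t$ varies on $\Delta$ by a factor at most $C(K_0)$.

Cover the good points by disks centered at a maximal $\delta_1/2$-separated subset. This yields measures $\mu_r'\le\mu_r$, of mass at least $1-3\delta$, such that
$$
\mu'_r\le C(K_0)\int m_\Delta\,d\pi_r(\Delta).
$$
Here $m_\Delta$ is normalized volume on $\Delta$ and $\pi_r$ has mass at most $1$. The disks form a $C^1$ precompact family, so the inequality passes to a limit $\mu'\le\mu$. The backward $f_0$-iterates of a limit disk remain tangent to the cone and shrink exponentially. Hence the disk lies in $W^F(x)$ for any $\mu$-regular point $x$ in it. Consequently, a Borel set of regular points that has zero volume in every leaf $W^F$ has $\mu$-measure at most $3\delta$. As $\delta$ is arbitrary, the conditional measures of $\mu$ are absolutely continuous.
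\end{proof}

Fix $\delta>0$ and a finite $\delta$-dense family of functions $\varphi$ in the space of $1$-Lipschitz functions that vanish at some base point. Put $\bar\varphi_r=\max_{\nu\in\cN_r}\int\varphi\,d\nu$.

In case (b), fix smooth plane fields in the cones around $F$ and $F'$. For an orbit segment in $W$, let $\Gamma$ be the logarithm of the Jacobian along the whole segment on the first plane field, minus the same quantity for the second.

To estimate $\Gamma$, we measure volume in $\Pi$ by projecting to $F$ along $E$, and in $\Pi'$ by projecting to $F'$ along $E\oplus L$. This changes $\Gamma$ by $O(1)$. With this convention, let $\Phi(y)$, for $y\in W^*$, be the minimum of
$$
\log|\det Df_0\mid\Pi|-\log|\det Df_0\mid\Pi'|
$$
over planes at $y$ in the enlarged cones. It is continuous. On $\Lambda^*$ the expression does not depend on the planes, so
\begin{equation}\label{e.Phi}
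\int\Phi\,d\mu=\lambda_L(f_0,\mu)\quad\text{for every invariant $\mu$ on }\Lambda^*.
\end{equation}

Call a segment $y_0,\dots,y_{T^2}$, of the chain or of one map $g_\omega$, \emph{bad} if it lies in $W$ and at least one of the following holds:
\begin{itemize}
\item[(i)] $\sum_{t<T^2}\varphi(y_t)>(\bar\varphi_r+\delta)T^2$ for one of the functions $\varphi$;
\item[(ii)] in case (b), it lies in $W^*$ and $\Gamma<\sum_{t<T^2}\Phi(y_t)+2cT^2$.
\end{itemize}

\begin{lemma}\label{l.ld}
For small $r$ and any initial point, the segment $X_0,\dots,X_{T^2}$ is bad with probability at most $r$.
\end{lemma}

\begin{proof}
Cut the segment into $T$ parts of length $T$. The average of $\varphi$ over each part has conditional expectation at most $\bar\varphi_r$. By Azuma's inequality, (i) has probability $O(e^{-T/C})$.

For (ii), follow the images $\Pi,\Pi'$ of the two initial planes, and stop if the chain leaves $W^*$. By \eqref{e.Dh}, the contribution of $h_a$ to $\Gamma$ at any step is
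$$
\log(1+\rho_a\alpha)-\log(1+\rho_a\alpha')+o(1),\qquad
\alpha=\ell_a(\pi_\Pi v_a),\quad\alpha'=\ell_a(\pi_{\Pi'}v_a).
$$
The numbers $\alpha,\alpha'$ are determined before the labels of $h_a$ are drawn, and $\rho_a$ has a symmetric law. By \eqref{e.proj}, the conditional expectation of the main term is
$$
\tfrac12\EE\big[\log(1-\rho_a^2\alpha^2)-\log(1-\rho_a^2\alpha'^2)\big]
\ge\tfrac12(\alpha'^2-\alpha^2)\EE\rho_a^2\ge\tfrac14\EE\rho_a^2.
$$
At each step $\chi_a\zeta=1$ for some $a$, and then $\frac14\EE\rho_a^2\ge2^{-d-3}\vep^2=4c$. The contribution of $f_0$ is at least $\Phi(X_t)-o(1)$. By Azuma's inequality, (ii) has probability $O(e^{-T^2/C})$. Both bounds are $o(r)$.
\end{proof}

\subsection{Frozen noise}

We now use the same $\omega$ at all steps, and write $g=g_\omega$. Put $s=r^{1/2}$ and $J=C_1T^2$, and take an $e^{-C_2T^2}$-dense set of at most $e^{CT^2}$ points $z\in W$. The large constants $C_1\ll C_2$ are specified in Subsection~\ref{ss.end}.

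Let $\Delta_z$ be the exponential image of the $\delta_0$-ball of a fixed smooth plane field in $\cC$. If $z,\dots,g^J(z)$ lie in $W$, let $D$ be the disk of radius $2s$ around $g^J(z)$ in $g^J(\Delta_z)$. Let $m$ be normalized volume on the concentric disk of radius $s$. Writing $y_t=g^t(y)$, define
$$
\Psi_z(\omega)=m\{y:\ y_0,\dots,y_T\in W\text{ and the segment }y_T,\dots,y_{T+T^2}\text{ is bad}\}.
$$
If the orbit of $z$ leaves $W$ by time $J$, set $\Psi_z(\omega)=0$.

\begin{lemma}\label{l.frozen}
For small $r$ there is $\omega$ such that $\Psi_z(\omega)\le2r^{1/10}$ for all the points $z$.
\end{lemma}

\begin{proof}
We begin with estimates valid for every $\omega$. By expansion and domination, the iterates of $\Delta_z$ have curvature $O(r^{-3})$ as long as they stay near $W$. Consider a disk of radius $\delta_0$ in such an iterate. On its $j$-th preimage, the logarithm of the Jacobian of $g$ varies by at most $\min\{10^{-3}\log\sigma,\,Cr^{-3}\sigma^{-j}\}$. Summing over $j$, we get that
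\begin{equation}\label{e.dist}
\text{backward iterates have volume distortion at most $r^{-1/100}$ on the disk.}
\end{equation}
The same is true for unstable disks of points of $\Lambda(g)$.

Let $m_t$ be the restriction of $m$ to the points that stay in $W$ up to time $t$, and let $s_t=\min\{\delta_0,s\sigma^t\}$. We claim that, for $x\in M$, $R>0$ and $t'<t$,
\begin{equation}\label{e.ball}
m_t\{d(y_t,x)\le R\}\le Cr^{-1/100}\frac R{s_t},\qquad
m_t\{d(y_t,y_{t'})\le R\}\le Cr^{-1/100}\frac R{s_t}.
\end{equation}
Indeed, the relevant points $y_t$ can be covered, with bounded overlap, by disks of radius $s_t$ in $g^t(D)$. In each disk, the set in question has diameter $O(R)$. For the second set this holds because any two of its points satisfy
$$
d(y_t,y'_t)\le2R+d(y_{t'},y'_{t'})\le2R+\sigma^{-1/2}d(y_t,y'_t).
$$
Now \eqref{e.ball} follows from \eqref{e.dist}.

Each label is located at a lattice point $ri$ of a chart. The germ of $g$ at $y$ depends only on the boundedly many labels located within $Cr$ of $y$; we say that $y$ \emph{uses} these. Fix $z$, and reveal successively the labels located within $3s$ of $z,g(z),\dots,g^{J-1}(z)$. They determine $D$ and $m$. Conditionally on them, the other labels are independent, with their original law. We work with this conditional probability.

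\emph{Expectation.} Fix $y$, and reveal successively the labels used by $y_0,y_1,\dots$. From time $T$ on, the orbit and its derivatives can be coupled with those of the chain started at $y_T$, until a previously revealed label is used. If that happens at time $t$, then $y_t$ is within $Cr$ of some earlier $y_{t'}$, or within $4s$ of some $g^j(z)$ with $j<J$. Since $s_t=\delta_0$ for $t\ge T$, Lemma~\ref{l.ld}, \eqref{e.ball} and Fubini's theorem give
$$
\EE\Psi_z\le r+CT^4r^{-1/100}s\le r^{1/10}.
$$

\emph{Concentration.} For an unrevealed label $b$, let $q_b(\omega)$ be the $m$-measure of the points that are counted in $\Psi_z(\omega)$ and use $b$ before time $T+T^2$. Changing the label $b$ decreases $\Psi_z$ by at most $q_b(\omega)$. By \eqref{e.ball}, $q_b\le CT^2r^{49/100}$. Also, $\sum_bq_b\le CT^2$. Hence
$$
\sum_bq_b^2\le v:=CT^4r^{49/100}.
$$
We apply the following inequality \cite[Theorem~6.7]{BLM}. Let $\Psi$ be a function of independent variables, and $\Psi^{(b)}$ be its infimum over the $b$-th variable. If $\sum_b(\Psi-\Psi^{(b)})^2\le v$ everywhere, then $\PP(\Psi>\EE\Psi+u)\le e^{-u^2/2v}$ for all $u>0$. With $u=r^{1/10}$, this gives
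$$
\PP\big(\Psi_z>2r^{1/10}\big)\le\exp(-r^{-1/4}).
$$
There are only $\exp(C(\log r)^4)$ points $z$, so the lemma follows.
\end{proof}

\subsection{Proof of Proposition~\ref{p.pert}}\label{ss.end}

Take $g=g_\omega$ as in Lemma~\ref{l.frozen}, and any $\nu\in G(g)$. In case (b), fix a compact neighborhood $W^{**}\subset\operatorname{int}W^*$ of $\Lambda^*$. Let $Y$ be the set of points of $\Lambda(g)$ whose orbit segment of length $T^2$ satisfies (i) with $2\delta$ in place of $\delta$, or (ii) with $W^{**}$ and $c$ in place of $W^*$ and $2c$. We show that $\nu(Y)$ is small.

Let $x\in\supp\nu$, and let $z$ be a point of the net closest to $g^{-J}(x)$. The disk $\Delta_{g^{-J}(x)}$ and the unstable plaque of $g^{-J}(x)$ pass through the same point. After $J$ graph transforms they are exponentially close in $J$. Replacing $g^{-J}(x)$ by $z$ moves the image by at most $e^{CJ-C_2T^2}$. So, given any $C_3$, we can choose $C_1$ and then $C_2$ such that the unstable disk $W^u_{s/2}(x)$ is within $e^{-C_3T^2}$ of the disk $D$ associated with $z$.

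Both disks are graphs of small slope over one plane, so the projection from the first to the second has Jacobian bounded above and below. For $C_3$ large, corresponding points stay $r$-close for $T+T^2$ iterates. Their values of $\Gamma$ differ by $O(1)$, because $\Gamma$ has Lipschitz constant at most $e^{CT^2}$. Thus the points of $W^u_{s/2}(x)\cap g^{-T}(Y)$ project to points counted in $\Psi_z(\omega)$, and $g^{-T}(Y)$ has relative volume at most $Cr^{1/10}$ in $W^u_{s/2}(x)$.

The support of $\nu$ consists of entire unstable leaves. It is covered by a bounded number of laminated boxes with plaques of size comparable to $\delta_0$. Each plaque is covered, with bounded overlap, by disks $W^u_{s/2}(x)$. By \eqref{e.dist}, the conditional density of $\nu$ varies on it by a factor at most $r^{-1/100}$. Therefore
\begin{equation}\label{e.Y}
\nu(Y)=\nu(g^{-T}(Y))\le Cr^{9/100}\quad\text{for every }\nu\in G(g).
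\end{equation}

Integrating Birkhoff sums, we get $\int\varphi\,d\nu\le\bar\varphi_r+3\delta$ for small $r$. By the minimax theorem, $\nu$ is within Wasserstein distance $5\delta$ of $\cN_r$. Let $\delta\to0$, with $r\to0$ fast enough, and call $g_n$ the resulting maps. Every accumulation point of measures $\nu_n\in G(g_n)$ is supported in $\Lambda(f_0)$ and is a limit of elements of $\cN_r$. By Lemma~\ref{l.noise}, the sequence regularizes $f_0$.

Finally, in case (b), suppose that $\nu_n(U)=0$ and $\nu_n\to\mu$. Then $\supp\nu_n\subset W^{**}$ for large $n$. Jacobians on planes in the cones are uniformly comparable to those on the invariant bundles of $g_n$. So \eqref{e.Y} gives
$$
\lambda_L(g_n,\nu_n)=T^{-2}\int\Gamma\,d\nu_n+o(1)\ge\int\Phi\,d\nu_n+c-o(1).
$$
By \eqref{e.Phi}, the right-hand side tends to $\lambda_L(f_0,\mu)+c$. \qed

\section{Construction of robust skeletons}

\subsection{Reduction to one-dimensional center bundles}

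Let $\cD$ be the set of $C^1$ diffeomorphisms that admit a filtration in which each non-empty piece is either a hyperbolic sink or has a dominated splitting
\begin{equation}\label{e.split}
E^{cs}\oplus L_l\oplus\dots\oplus L_1\oplus E^u,
\end{equation}
where $l\ge0$, the $L_j$ are line bundles, $E^u\ne0$ is uniformly expanding, and all measures in $G(f)$ have only negative exponents along $E^{cs}$. By Lemma~\ref{l.G} and subadditivity, $\cD$ is open. It contains every $\cP_l$ and every $C^{1+}$ diffeomorphism with mostly contracting center, with $M$ as the only piece.

\begin{lemma}\label{l.D}
The set $\cD$ is dense in the open set of diffeomorphisms that can be approximated neither by homoclinic tangencies nor by maps with infinitely many sinks.
\end{lemma}

\begin{proof}
On this open set, the number of hyperbolic sinks is finite and lower semi-continuous. By Baire's theorem it is locally constant on an open and dense subset. By Crovisier, Sambarino, Yang~\cite{CSY}, for a dense set of $f$ in that subset every chain recurrence class has a dominated splitting $E^s\oplus L_l\oplus\dots\oplus L_1\oplus E^u$, where the $L_j$ are line bundles and $E^s,E^u$ are uniform but possibly trivial.

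Consider a class that is not a hyperbolic sink and has $E^u=0$. Then $l\ge1$. If $L_1$ were not uniformly expanding, the class would carry an ergodic measure without positive exponents. Ma\~n\'e's ergodic closing lemma and Franks' lemma would then create an additional sink, by an arbitrarily small perturbation. So $L_1$ is uniformly expanding, and we rename it $E^u$.

The splittings extend to all invariant sets close to the classes. Finitely many levels of a complete Lyapunov function then give the required filtration.
\end{proof}

From now on we work in an open subset of $\cD$ where the filtration and the splittings persist, and we fix a piece $\Lambda\subset V_a\setminus V_{a-1}$ that satisfies \eqref{e.split}. For $0\le j\le l$, put
$$
F_j=L_j\oplus\dots\oplus L_1\oplus E^u\quad\text{and}\quad E_j=E^{cs}\oplus L_l\oplus\dots\oplus L_{j+1}.
$$
Write $\lambda_j=\lambda_{L_j}$, with the conventions $\lambda_0=+\infty$ and $\lambda_{l+1}=-\infty$. For an ergodic element of $G(g)$, the exponents along $F_j$ are all positive if $\lambda_j>0$, and those along $E_j$ are all negative if $\lambda_{j+1}<0$.

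\subsection{Regular trapping regions}

Let $U\subset V_a\setminus V_{a-1}$ be a trapping region. Its maximal invariant set is a piece of the filtration $\emptyset\subset U\subset M$. We call $U$ \emph{regular} for $g$ if this piece has a block $P(g)$, for one of the splittings $E_j\oplus F_j$, that contains a periodic point and is charged by every $\nu\in G(g)$ with $\nu(U)=1$. This property depends only on $g\mid\overline U$. It is $C^1$ open, by Lemma~\ref{l.G} and Corollary~\ref{c.lsc}.

We call $f$ \emph{generic} if it has the following properties, where $p,q$ are hyperbolic periodic points and $p_g$ is the continuation of $p$.
\begin{itemize}
\item[(G1)] The map $g\mapsto G(g)$ is continuous at $f$, for the Hausdorff topology.
\item[(G2)] Every ergodic measure is a limit of periodic measures.
\item[(G3)] If $W^u(\Orb(p))\subset C(p,f)$, then $C(p,f)$ has a basis of trapping neighborhoods.
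\item[(G4)] If $q\in C(p,f)$ and $\dim W^u(q)\ge\dim W^u(p)$, then $W^u(q)$ has a transverse intersection with $W^s(\Orb(p))$.
\item[(G5)] If $f$ is approximated by maps $g$ such that $p_g$ lies in a regular trapping region, then $p$ lies in a regular trapping region of $f$.
\end{itemize}
Each holds on a residual set. For (G1) this follows from upper semi-continuity. For (G2) see~\cite{ABC}. Properties (G3) and (G4) are standard consequences of the connecting lemmas~\cite{BC,ABCDW}. For (G5), cover all hyperbolic periodic points by countably many local continuations and, for each one, remove the boundary of the open set where it lies in a regular trapping region.

\begin{proposition}\label{p.key}
Let $f$ be generic, $0\le j\le l$, and let $\mu\in G(f)$ be ergodic with $\lambda_{j+1}(f,\mu)<0$. Suppose that $\lambda_j>0$ for all elements of $G(f)$ supported in the chain recurrence class of $\mu$. Then $\mu$ is supported in a regular trapping region.
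\end{proposition}

\begin{proof}
Replacing $\Lambda$ by a smaller piece around that class, we may suppose that $\lambda_j>0$ on all of $G(f)$. Property (G1) is inherited, by restricting measures and normalizing. Lemma~\ref{l.block} gives a block $P=H^u\cap H^s\cap B$ for $E_j\oplus F_j$ with $\mu(P(f))>0$, and a periodic point $p\in P(f)$ in the class of $\mu$. By Lemma~\ref{l.G}, Corollary~\ref{c.lsc} and (G1), there are a $C^1$ neighborhood $\cV$ of $f$ and a closed neighborhood $\cN$ of $\mu$ such that, for all $g\in\cV$:
\begin{itemize}
\item $p_g\in P(g)$, and $p_g$ is the only fixed point of $g^{\operatorname{per}(p)}$ in a fixed closed ball;
\item $\int\psi^ud\nu<0$ for all $\nu\in G(g)$;
\item $G(g)\cap\cN$ is non-empty, and all its elements charge $P(g)$.
\end{itemize}
By (G5), it suffices to show that $p_g$ lies in a regular trapping region for a dense set of $g\in\cV$.

\smallskip
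\emph{Step 1: an SRB measure.} Let $f_0\in\cV$ be $C^\infty$. Take $g_n$ as in Proposition~\ref{p.pert}(a), and $\nu_n\in G(g_n)\cap\cN$. Any accumulation point lies in $G(f_0)\cap\cN$. So it expands $F_j$, is a Gibbs $F_j$-state, and charges $P(f_0)$. Thus there is an ergodic Gibbs $F_j$-state $\nu(f_0)$ that charges $P(f_0)$. By Lemma~\ref{l.hopf}, it is unique, and
\begin{equation}\label{e.Wu}
W^u(\Orb(p_g))\subset C(p_g,g)
\end{equation}
for $g=f_0$. Passing to the limit, \eqref{e.Wu} holds for all $g\in\cV$.

\smallskip
\emph{Step 2: no competing measures.} For $g\in\cV$, let
$$
Z(g)=\{\nu\in G(g):\ \supp\nu\subset C(p_g,g)\text{ and }\nu(H^u(g)\cap B)=0\}.
$$
By Corollary~\ref{c.lsc} and the semi-continuity of chain recurrence classes,
\begin{equation}\label{e.Z}
\parbox{0.85\textwidth}{if $g_n\to g$ uniformly, with $g_n,g\in\cV$, and $\nu_n\in Z(g_n)$ converge to $\nu\in G(g)$, then $\nu\in Z(g)$.}
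\end{equation}
In particular, $Z(g)$ is hereditary and varies upper semi-continuously in the $C^1$ topology. We claim that the open set $\{g:Z(g)=\emptyset\}$ is dense in $\cV$.

Suppose instead that $Z(g)\ne\emptyset$ throughout some non-empty open set $\cV'\subset\cV$. Let $i\in\{j,\dots,l\}$ be the largest index such that $\lambda_i>0$ on all of $Z(g)$ for some $g\in\cV'$. Shrinking $\cV'$, this holds for every $g\in\cV'$. By maximality, every such $Z(g)$ contains a measure with $\lambda_{i+1}\le0$.

Suppose that $i<l$. Apply Proposition~\ref{p.pert}(b) at a point of $\cV'$, with $L=L_{i+1}$ and $U=\emptyset$. We obtain $c>0$ and an open set $\cV_0\subset\cV'$. Given a $C^\infty$ map $f_0\in\cV_0$, take the regularizing sequence $g_n\in\cV'$ and measures $\nu_n\in Z(g_n)$ with $\lambda_{i+1}\le0$. By \eqref{e.Z}, an accumulation point belongs to $Z(f_0)$. So it expands $F_i$, by Lemma~\ref{l.block}, and it is a Gibbs $F_i$-state with $\lambda_{i+1}\le-c$. Taking an ergodic component, we conclude that
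\begin{equation}\label{e.comp}
\parbox{0.85\textwidth}{for every $C^\infty$ map $f_0\in\cV_0$, the set $Z(f_0)$ contains an ergodic Gibbs $F_i$-state $\nu'(f_0)$ with $\lambda_{i+1}\le-c$.}
\end{equation}
If $i=l$, the same follows from Proposition~\ref{p.pert}(a), with $\cV_0=\cV'$ and $c=1$.

Take a generic $f'\in\cV_0$ and $C^\infty$ maps $f_n\to f'$ in the $C^1$ topology. We may assume that $\nu'(f_n)\to\nu'\in Z(f')$, and then $\lambda_{i+1}(f',\nu')\le-c$. Apply Lemma~\ref{l.block} to $Z(f')$, $\nu'$ and $E_i\oplus F_i$. It gives a block $\tilde P=\tilde H^u\cap\tilde H^s\cap\tilde B$, charged by $\nu'$, and a periodic point $q\in\tilde P(f')\cap C(p_{f'},f')$.

By Corollary~\ref{c.lsc}, for large $n$ the measure $\nu'(f_n)$ charges $\tilde H^u(f_n)\cap\tilde B$, and $q_{f_n}\in\tilde P(f_n)$. So a positive measure set of its leaves $W^{F_i}$ cut $W^s(q_{f_n})$ transversely. The transverse intersection given by (G4) persists for $f_n$. By the inclination lemma, these leaves also cut $W^s(\Orb(p_{f_n}))$ transversely. Then $\nu'(f_n)=\nu(f_n)$, by Lemma~\ref{l.hopf}. This is impossible, because $\nu(f_n)$ charges $H^u(f_n)\cap B$. The claim is proved.

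\smallskip
\emph{Step 3: conclusion.} Take any generic $f'\in\cV$ with $Z(f')=\emptyset$. By \eqref{e.Wu} and (G3), the class $C(p_{f'},f')$ has arbitrarily small trapping neighborhoods $U$. If $U$ is small enough and $g$ is close enough to $f'$, then every $\nu\in G(g)$ with $\nu(U)=1$ charges $H^u(g)\cap B$. Otherwise, Lemma~\ref{l.G} and Corollary~\ref{c.lsc} would produce an element of $Z(f')$.

Let $f_0$ be $C^\infty$ and close to $f'$, and take $g_n\to f_0$ as in Proposition~\ref{p.pert}(a). Any accumulation point of measures $\nu_n\in G(g_n)$ with $\nu_n(U)=1$ is a Gibbs $F_j$-state of $f_0$, supported in $U$. Its ergodic components charge $H^u(f_0)\cap B$, so it equals $\nu(f_0)$, by Lemma~\ref{l.hopf}. By Corollary~\ref{c.lsc}, for large $n$ all such $\nu_n$ charge $P(g_n)$. Hence $U$ is regular for $g_n$. The maps so obtained are dense in $\cV$.
\end{proof}

\subsection{Removing zero exponents}

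For $0\le j\le l+1$, let $\cS_j$ be the set of $g$ that have a finite, possibly empty, union $U$ of regular trapping regions such that
$$
\lambda_j(g,\nu)>0\quad\text{for all $\nu\in G(g)$ with }\nu(U)=0.
$$
By Lemma~\ref{l.G}, each $\cS_j$ is open. For $j=l+1$ the condition means that all elements of $G(g)$ are supported in $U$.

\begin{proposition}\label{p.dense}
Every $\cS_j$ is dense.
\end{proposition}

\begin{proof}
This is trivial for $j=0$. Assume it for some $j\le l$, and take a generic $f\in\cS_j$ and a neighborhood $\cV$ of $f$. A chain recurrence class is either contained in a given trapping region or disjoint from it. So, by Proposition~\ref{p.key}, every ergodic $\mu\in G(f)$ with $\lambda_{j+1}<0$ is supported in a regular trapping region. Hence every $\nu\in G(f)$ with $\lambda_{j+1}<0$ charges such a region, and charging a given region is an open condition on $\nu$.

If $j=l$, compactness of $G(f)$ shows that $f\in\cS_{l+1}$.

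If $j<l$, take $c$ and $\cV_0$ from Proposition~\ref{p.pert}(b), for $L=L_{j+1}$. The set of $\nu\in G(f)$ with $\lambda_{j+1}\le-c/2$ is compact. So there is a finite union $U$ of regular trapping regions such that
$$
\lambda_{j+1}(f,\nu)>-c/2\quad\text{for all $\nu\in G(f)$ with }\nu(U)=0.
$$
All this remains true for a $C^\infty$ map $f_0\in\cV_0$ close enough to $f$. Let $g_n\in\cV$ be the sequence associated with $f_0$ and $U$; here it matters that $c$ does not depend on $U$. By the last claim of Proposition~\ref{p.pert}(b), the regions are regular for $g_n$ when $n$ is large. Moreover, any $\nu_n\in G(g_n)$ with $\nu_n(U)=0$ satisfy $\liminf\lambda_{j+1}(g_n,\nu_n)\ge c/2$. So $g_n\in\cS_{j+1}$ for large $n$.
\end{proof}

\subsection{Proof of Theorems~\ref{t.A} and~\ref{t.B}}\label{ss.AB}

Intersect the sets $\cS_{l+1}$ over the finitely many pieces that are not sinks. Let $\cO$ be the union of these intersections over all local choices of filtration and splittings. By Proposition~\ref{p.dense}, $\cO$ is open and dense in $\cD$. Together with Lemma~\ref{l.D}, this gives all the density claims. We must show that every $f\in\cO$ has a robust skeleton.

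First, the regular regions can be taken pairwise disjoint. Suppose that two of them intersect. The intersection is a trapping region, so it carries Gibbs $u$-states of nearby smooth maps, and hence an ergodic element of $G(f)$. The chain recurrence class of that measure lies in the intersection. It contains the periodic points of both blocks, so it supports all elements of $G(f)$ carried by either region. Thus we may replace the two regions by their intersection.

Add small trapping neighborhoods of the sinks. We obtain disjoint regions $U_1,\dots,U_k$. Let $p_i\in U_i$ be the periodic point in the block, or a point of the sink. All this structure persists in a $C^1$ neighborhood of $f$. Let $g$ be a $C^{1+}$ map in that neighborhood.

\emph{Almost every orbit enters some $U_i$.} Every $\omega$-limit set lies in one piece. If the claim failed, a set of positive volume would consist of points whose forward orbits avoid all the $U_i$, stay close to one piece $\Lambda(g)$ of type \eqref{e.split}, and converge to it. By Fubini's theorem, this set has positive volume in some smooth disk tangent to the unstable cone. Push forward the normalized restriction of that volume. By the bounded distortion argument of Pesin and Sinai \cite[Section~11.2]{BDV}, any Ces\`aro limit is a Gibbs $u$-state on $\Lambda(g)$. It gives zero mass to all the $U_i$, contradicting $g\in\cS_{l+1}$.

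Everything else is clear for sinks. So let $U_i$ be regular, with block $P$ and splitting $E\oplus F$. We claim that
\begin{equation}\label{e.unique}
\parbox{0.85\textwidth}{at most one $\mu\in G(g)$ satisfies $\mu(U_i)=1$ and $h(g,\mu)\ge\int\log|\det Dg\mid F|\,d\mu$, and it is an ergodic hyperbolic SRB measure.}
\end{equation}
Indeed, the ergodic components of $\mu$ charge $P(g)$, so they are hyperbolic with unstable bundle $F$. By Ruelle's inequality, almost all of them satisfy the entropy formula. Thus they are Gibbs $F$-states~\cite{LY,Br}, and Lemma~\ref{l.hopf} gives uniqueness.

For Lebesgue almost every $x\in U_i$, every accumulation point of the empirical measures is a Gibbs $u$-state~\cite{BDV,CYZ}. It also satisfies the entropy inequality in \eqref{e.unique}: this holds for almost every orbit whose $\omega$-limit set lies in a given compact invariant set with a dominated splitting $E\oplus F$, by~\cite{CCE,CYZ}. So the measure in \eqref{e.unique} exists, and its basin contains almost all of $A_i(g)$. Call it $\mu_i(g)$. The sets $A_i(g)$ are disjoint and cover almost every point. This proves property (1) and the first part of (3). Property (2) is in Lemma~\ref{l.hopf}.

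It remains to see that $W^s(\Orb(p_i))$ is dense in $A_i(g)$. Take a typical point $y\in P(g)$ in the support of $\mu_i(g)\mid P(g)$. Its local stable manifold is $C^1$ accumulated by $W^s(\Orb(p_i))$. Let $x\in B(\mu_i(g))$. After iterating, we may suppose that its forward orbit stays close to the maximal invariant set of $U_i$. Apply Lemma~\ref{l.tail} to long segments of this orbit, extended periodically. As in Corollary~\ref{c.lsc}, we find arbitrarily large $t$ such that $g^t(x)$ is arbitrarily close to $y$ and
$$
\sum_{j<m}\psi^u(g^{t-j}x)<K\quad\text{for all }m\le t.
$$
Let $D$ be any small disk through $x$ tangent to the cone around $F$. At such times, $g^t(D)$ contains a disk of uniform radius around $g^t(x)$. It cuts $W^s_{loc}(y)$ transversely, and so it meets $W^s(\Orb(p_i))$. Hence $x$ lies in the closure of $W^s(\Orb(p_i))$. Since the basin is dense in $A_i(g)$, property (3) follows. This proves Theorem~\ref{t.A}.

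For the last part of Theorem~\ref{t.B}, take $\Lambda=M$ and the open and dense set $\cS_2\subset\cP_1$. The only non-empty trapping region of a transitive map is $M$. So $k=1$ and $M$ is regular. Then all ergodic Gibbs $u$-states charge one block, and their center exponents all have the same strict sign. \qed

\section{Continuity of measures and basins}

We now prove Theorem~\ref{t.C}. For sinks the continuity of $\mu_i$ is clear, so let $U_i$ be regular, with block $P$ and splitting $E\oplus F$. As in~\cite{Y2,MC}, we use a weak form of expansiveness.

\begin{lemma}\label{l.exp}
There is $\delta>0$ such that, for all $\tilde g$ that are $C^1$ close to $g$, the following holds. If $x$ visits $P(\tilde g)$ infinitely often in both time directions, and $d(\tilde g^tx,\tilde g^ty)<\delta$ for all $t\in\ZZ$, then $y=x$.
\end{lemma}

\begin{proof}
Let $v_t$ represent $\tilde g^ty$ in the exponential chart at $\tilde g^tx$. For small $\delta$, the vector $v_{t+1}$ equals $D\tilde g(v_t)$ up to an arbitrarily small relative error. Suppose that some $v_t$ lies in a narrow cone around $F$. Then so do all the later ones. At each later visit $t'$ to $H^u(\tilde g)$, estimate \eqref{e.gauge} gives $\|v_t\|\le Ce^{-\kappa(t'-t)/2}\delta$, and so $v_t=0$. In the opposite case, domination forces all the $v_t$ into a narrow cone around $E$. Then we argue in the same way with the past visits to $H^s(\tilde g)$.
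\end{proof}

Let $\mu$ be the limit of a subsequence of $\mu_i(g_n)$. By Lemma~\ref{l.G}, $\mu\in G(g)$, and $\mu(U_i)=1$. Take a finite partition $\alpha$ of diameter less than $\delta$, with $\mu(\partial\alpha)=0$. By Lemma~\ref{l.exp}, it is generating for $\mu_i(g_n)$ when $n$ is large. Therefore, along the subsequence,
$$
h(g,\mu)\ge h(g,\mu,\alpha)\ge\limsup_nh(g_n,\mu_i(g_n))=\int\log|\det Dg\mid F|\,d\mu.
$$
By \eqref{e.unique}, $\mu=\mu_i(g)$. This proves the convergence of the measures.

Since $U_i$ is open, each point of $A_i(g)$ belongs to $A_i(g_n)$ for all large $n$. Hence $\vol(A_i(g)\setminus A_i(g_n))\to0$ for every $i$. For each of the maps, the sets $A_1,\dots,A_k$ partition $M$ up to zero volume. So
$$
\vol\big(A_i(g_n)\setminus A_i(g)\big)\le\sum_{j\ne i}\vol\big(A_j(g)\setminus A_j(g_n)\big)\to0.
$$
By property (3), this is the convergence of the basins. \qed

\end{document}
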